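\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Nb}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\eb}{e_{\mathrm{bcc}}}
\DeclareMathOperator{\arccot}{arccot}

\title[Crystallization to the bcc lattice]{Crystallization to the body-centred cubic lattice for square-well and smooth pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ground states of $N$ identical particles in $\R^3$ with a radial pair interaction. For hard spheres of diameter $1$ with an attractive square well of depth $1$ and range $\lambda$, we prove that the minimal energy satisfies
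\[
-7N+cN^{2/3}\le \E(N)\le -7N+CN^{2/3}
\]
for all $\lambda$ in an interval with left endpoint $2/\sqrt3$. All but $O(N^{2/3})$ particles of a minimizer have a body-centred cubic (bcc) neighbourhood.

The proof rests on a sharp geometric inequality. In a packing of balls of diameter $1$, a centre has on average at most $14$ other centres within distance $2/\sqrt3$, although an individual centre can have $16$. The bcc lattice is the only periodic packing that attains the bound.

We also prove bcc crystallization for a class of smooth one-well potentials with tails of order $r^{-p}$, $p>6$. No three-body term, density constraint or periodicity assumption is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The minimization problem}
Given $V:(0,\infty)\to\R\cup\{+\infty\}$ and a finite set $X\subset\R^3$, put
\[
\E[V](X):=\sum_{\{x,y\}\subset X}V(|x-y|),\qquad \E[V](N):=\inf_{\#X=N}\E[V](X).
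\]
The crystallization problem asks whether, for large $N$, the infimum is attained to leading order by a periodic structure, and by which one \cite{BL}. A standard model with repulsion and attraction is the \emph{square-well potential}
\[
V_\lambda(r):=\begin{cases}+\infty,&r<1,\\ -1,&1\le r\le\lambda,\\ 0,&r>\lambda.\end{cases}
\]
Minimizing $\E[V_\lambda]$ means maximizing the number of pairs at distance at most $\lambda$ in a \emph{$1$-separated} set, that is, a set whose mutual distances are at least $1$.

We normalize the bcc lattice as
\[
\Lambda:=\tfrac1{\sqrt3}\{z\in\Z^3:\ z_1\equiv z_2\equiv z_3 \bmod 2\},\qquad \lambda_0:=\tfrac2{\sqrt3}.
\]
It has $8$ \emph{short} vectors of length $1$ and $6$ \emph{long} vectors of length $\lambda_0$. The next length is $\sqrt{8/3}$. The origin and these $14$ vectors form the \emph{star} $S$. The energy per particle of $\Lambda$ is
\[
\eb[V]:=\frac12\sum_{z\in\Lambda\setminus\{0\}}V(|z|),
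\]
so that $\eb[V_\lambda]=-7$ for $\lambda_0\le\lambda<\sqrt{8/3}$.

\subsection{Main results}
A particle can have more than $14$ neighbours within distance $\lambda_0$. Inscribe four horizontal squares in the unit sphere at heights $\pm0.23$ and $\pm0.78$, turning each by $45^\circ$ relative to the one above it. The scalar products of distinct vertices are below $5/8$. After dilation by $\lambda_0$, these $16$ points and the origin form a $1$-separated set.

Our first result says that such excesses are always compensated elsewhere.

\begin{theorem}\label{thm1}
Let $X\subset\R^3$ be $1$-separated.
\begin{enumerate}
\item[(i)] If $\#X=N$, then at most $7N$ pairs of points of $X$ have distance at most $\lambda_0$.
\item[(ii)] If $X\neq\emptyset$ is periodic under a lattice of rank three, then a point of $X$ has on average at most $14$ other points within distance $\lambda_0$. Equality holds if and only if $X$ is congruent to $\Lambda$.
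\end{enumerate}
\end{theorem}

The compensation is expressed by an explicit piecewise affine function $\psi$ of an angle, with two properties.
\begin{enumerate}
\item[(a)] The sum of $\psi$ over the angles of a triangle with sides in $[1,\lambda_0]$ is nonnegative.
\item[(b)] If a particle has $n$ neighbours, the sum of $\psi$ over the angles that such triangles make at this particle is at most $30(14-n)$.
\end{enumerate}
Summing (b) over all particles and applying (a) gives the bound. Equality in (b) holds only for $S$, and this allows us to widen the well.

We say that $x\in X$ has an \emph{$(\ep,L)$-bcc neighbourhood} if there are $Q\in O(3)$ and a bijection $f:S\to X\cap\overline B(x,\lambda_0+\ep)$ with $|f(s)-x-Qs|\le L\ep$ for all $s\in S$.

\begin{theorem}\label{thm2}
There are $\ep_0,c,C>0$ and $L\ge1$ such that, for $\lambda=\lambda_0+\ep$ with $0\le\ep\le\ep_0$ and for every $N\ge1$,
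\[
-7N+cN^{2/3}\le\E[V_\lambda](N)\le-7N+CN^{2/3}.
\]
In every minimizer, all but at most $CN^{2/3}$ points have an $(\ep,L)$-bcc neighbourhood.
\end{theorem}

For $\lambda=\lambda_0$ these neighbourhoods are exactly congruent to $S$. The endpoint $\lambda_0$ is sharp (Remark \ref{rem:sharp}). The constant $\ep_0$ comes from a compactness argument and is not explicit.

Our last result allows smooth potentials of infinite range. With $L$ as above and positive parameters $\ep,\eta,K,p$, consider the following conditions.
\begin{enumerate}
\item[(A)] $V\ge-1$ everywhere, and $V\ge K$ on $(0,1-\ep)$.
\item[(B)] For $\ell\in\{1,\lambda_0\}$, $V$ is differentiable at $\ell$, $V(\ell)\le-1+\eta$, $|V'(\ell)|\le\eta$, and
\[
V(r)\ge V(\ell)+V'(\ell)(r-\ell)+(r-\ell)^2\qquad\text{for }|r-\ell|\le L\ep.
\]
\item[(C)] On $(\lambda_0+\ep,\infty)$, $V$ is $C^2$ and $|V(r)|+r|V'(r)|+r^2|V''(r)|\le\eta r^{-p}$.
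\item[(D)] $\sum_{z\in\Lambda\setminus\{0\}}|z|V'(|z|)=0$.
\end{enumerate}

\begin{theorem}\label{thm3}
For every $p>6$ there are $\ep_1,\eta,K,c,C>0$ with the following property. If $0<\ep\le\ep_1$ and $V$ satisfies {\rm(A)--(D)}, then for every $N\ge1$
\[
N\eb[V]+cN^{2/3}\le\E[V](N)\le N\eb[V]+CN^{2/3}.
\]
In every minimizer, all but at most $CN^{2/3}$ points have an $(\ep,L)$-bcc neighbourhood.
\end{theorem}

\subsection{Previous results on the optimality of the bcc lattice}
S\"ut\H{o} \cite{Su} proved that bcc is the unique periodic ground state, at one particular density, for interactions whose Fourier transform is positive in a ball and zero outside it. These interactions oscillate at large distances, and their ground states are degenerate at all higher densities.

Recent results treat Coulomb-type energies within restricted classes of configurations. Among Bravais lattices of fixed density, the optimality of bcc is established for the Coulomb energy in \cite{MN}, and for Yukawa and Riesz energies in suitable parameter ranges in \cite{LW,QCHL}. Coulomb systems with three points per period are treated in \cite{three}.

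For Lennard-Jones potentials, by contrast, lattice sums show bcc to be unstable or at best metastable \cite{BCS}. For square wells that are not too narrow, crystals which are not close-packed have been found numerically \cite{SNV}. We know of no earlier proof that bcc is optimal among all configurations for a square well or for any other one-well potential.

\subsection{Previous results on other lattices and comparison of the methods}
In the plane, crystallization to the triangular lattice was proved for sticky discs by Heitmann and Radin \cite{HR}, and for smooth narrow wells by Theil \cite{T}. B\'etermin, De Luca and Petrache \cite{BDP} obtained the square lattice for $V_{\sqrt2}$ and related smooth potentials. Their well, like ours, covers two shells of the lattice and thereby makes its cells rigid.

In space, the kissing number $12$ \cite{SW,Le} gives the asymptotic energy $-6$ per particle for very narrow square wells. Every close-packed stacking attains this value, so no single crystal is selected. Flatley and Theil \cite{FT} proved crystallization to the face-centred cubic lattice after adding a three-body potential, and left open whether that term can be removed. Theorem \ref{thm3} gives three-dimensional crystallization for localized potentials with no three-body term. It does not answer their question for the face-centred cubic lattice itself.

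Each of these proofs uses a sharp bound on the number of neighbours of a single particle. The corresponding bound is false in our setting, and the main new ingredient is its replacement by (a) and (b).

Several of our tools are known. Bounding spherical codes through areas of triangles is classical \cite{FTo,Le}. Local contributions are redistributed between neighbouring balls in the work of Kuperberg and Schramm \cite{KS} and of Hales \cite{H}. Section \ref{sec:long} follows the scheme of \cite{T,FT}, which consists of a separation bound, local reference configurations and a resummation along paths. As in \cite{BDP}, a chain estimate and John's lifting argument \cite{J} provide all the large-scale rigidity that we need.

\subsection{Comments on the hypotheses on $V$}
Condition (D) says that the energy of $t\Lambda$ is stationary at $t=1$, and so fixes the unit of length. Condition (B) is a convexity requirement near the two bond lengths. Conditions (B) and (C) together force a steep outer wall, so the Lennard-Jones potential is not covered.

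Smooth one-well examples are obtained as follows. Take the tail $-\eta'r^{-p}$ with $\eta'$ much smaller than $\eta$. Choose slopes $V'(1)<0<V'(\lambda_0)$ of modulus at most $\eta$ that satisfy (D). For small $\ep$ there is a smooth strictly convex function on $[1-\ep/2,\lambda_0+\ep/2]$ with these slopes, with minimum $-1$, and with second derivative greater than $2$ within distance $L\ep$ of $1$ and $\lambda_0$. Join it monotonically to a repulsive core and to the tail, staying above the two parabolas in (B).

Below, $c$, $C$ and the constants implicit in $O(\cdot)$ are absolute, except that in Section \ref{sec:long} they may depend on $p$.

\section{Proof of Theorem \ref{thm1}}\label{sec:sharp}

In this section a \emph{bond} is a pair of points at distance at most $\lambda_0$. The star $S$ has $50$ bonds. Of these, $8$ short and $6$ long ones contain $0$ and are called \emph{radial}. The other $24$ short and $12$ long ones are called \emph{outer}. The symmetry group $G$ of $S$ has order $48$ and is transitive on each of these four classes.

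A \emph{cell} is a set of four pairwise bonded points of $\Lambda$. The convex hulls of the cells form the Delaunay triangulation of $\Lambda$. The $24$ of them that contain $0$ fill the rhombic dodecahedron $\operatorname{conv}S$. Every cell is an affine basis of $\Lambda$ over $\Z$. Every bonded triangle of $\Lambda$ lies in a cell and has sides $1,1,\lambda_0$. The covering radius of $\Lambda$ is $\sqrt{5/12}<0.65$.

\subsection{The angular weight}
We measure angles and spherical distances in degrees. Spherical area is measured by angular excess, so the unit sphere $\mathbb S^2$ has area $720$. Put
\begin{align*}
\theta_1&:=\arccos\tfrac58\approx51.318,&\theta_2&:=\arccos\tfrac1{\sqrt3}\approx54.736,\\
\theta_3&:=\arccos\tfrac{\sqrt3}4\approx64.341,&\theta_4&:=\arccos\tfrac13\approx70.529.
\end{align*}
The triangles with sides $(1,1,\lambda_0)$ and $(1,\lambda_0,\lambda_0)$ have angles $(\theta_2,\theta_2,\theta_4)$ and $(\theta_1,\theta_3,\theta_3)$, respectively. Define $\psi:[\theta_1,180]\to\R$ by
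\begin{equation}\label{psi}
\psi(\theta_1)=-4.4,\qquad\psi(\theta_2)=-2.2,\qquad\psi(\theta_3)=2.2,\qquad\psi(\theta_4)=4.4,
\end{equation}
by affine interpolation between consecutive nodes, and by $\psi=0$ on $(\theta_4,180]$.

The three slopes are approximately $0.64$, $0.46$ and $0.36$, so $\psi$ is increasing and concave on $[\theta_1,\theta_4]$. Since $(\theta_2+\theta_3)/2<60$, we also have
\begin{equation}\label{pos}
\psi\ge0\quad\text{on }[60,180].
\end{equation}

\begin{lemma}[Euclidean triangles]\label{lem:euc}
Consider a triangle with sides $a,b\in[1,\lambda_0]$ and $c\ge1$.
\begin{enumerate}
\item[(i)] The angle opposite $c$ is at least $\theta_1$. If $c\ge\lambda_0$, it is at least $60$. If $c\le\lambda_0$, it is at most $\theta_4$, with equality only for $a=b=1$, $c=\lambda_0$.
\item[(ii)] If $c\le\lambda_0$, the three angles satisfy $\psi(\alpha)+\psi(\beta)+\psi(\gamma)\ge0$.
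\end{enumerate}
\end{lemma}

\begin{proof}
(i) The cosine of the angle is at most $(a^2+b^2-1)/(2ab)$. This expression increases in each variable on $[1,\lambda_0]^2$ and equals $5/8$ at $a=b=\lambda_0$. If $c\ge\lambda_0$, then $c$ is a longest side. If $c\le\lambda_0$, the cosine is at least $1-c^2/(2ab)\ge1/3$, with the stated equality case.

(ii) Let $\alpha\le\beta\le\gamma$. Then $(\alpha,\gamma)$ lies in the cone
\[
2\alpha+\gamma\le180\le\alpha+2\gamma.
\]
This cone has apex $P_0=(60,60)$, and its boundary rays pass through $P_1=(\theta_1,\theta_3)$ and $P_2=(\theta_2,\theta_4)$.

We claim that $(\alpha,\gamma)$ lies on or below the line $P_1P_2$. For $\alpha\ge\theta_2$ this follows from $\gamma\le\theta_4$, since the line has positive slope. For $\theta_1\le\alpha\le\theta_2$, the law of sines gives $\gamma\le g(\alpha):=\arcsin(\lambda_0\sin\alpha)$. The graph of $g$ passes through $P_1$ and $P_2$. Moreover $g$ is convex, because $g'>0$ and
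\[
(g')^2=1+\frac{\lambda_0^2-1}{1-\lambda_0^2\sin^2\alpha}
\]
is increasing. This proves the claim.

Thus $(\alpha,\gamma)$ belongs to the triangle $P_0P_1P_2$. The function $\psi(\alpha)+\psi(180-\alpha-\gamma)+\psi(\gamma)$ is concave on this triangle, and its values at the vertices are $3\psi(60)\ge0$, $0$ and $0$.
\end{proof}

The second property of $\psi$ is proved in Appendix \ref{app}.

\begin{lemma}[Spherical triangles]\label{lem:sph}
If a spherical triangle has sides $a,b,c\ge\theta_1$ and circumradius less than $\theta_1$, then its area $E$ satisfies
\begin{equation}\label{area}
E\ge30+\psi(a)+\psi(b)+\psi(c).
\end{equation}
Equality holds only if $(a,b,c)$ is a permutation of $(\theta_2,\theta_2,\theta_4)$.
\end{lemma}

\subsection{An inequality for spherical codes}
Let $Y_*\subset\mathbb S^2$ be the set of directions of the $14$ nonzero vectors of $S$. It has $24$ pairs at distance $\theta_2$ and $12$ pairs at distance $\theta_4$. All other pairs are at distance at least $90$.

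\begin{proposition}\label{prop:code}
If the mutual distances in $Y\subset\mathbb S^2$ are at least $\theta_1$, then
\[
F(Y):=30\,\#Y+\sum_{\{y,y'\}\subset Y}\psi(\angle(y,y'))\le420.
\]
Equality holds if and only if $Y$ is congruent to $Y_*$.
\end{proposition}

\begin{proof}
\textbf{Step 1: saturation.} Suppose that $y\in\mathbb S^2$ has distance at least $\theta_1$ from every point of $Y$. Two points of $Y$ within distance $60$ of $y$ subtend at $y$ an angle whose cosine is at most
\[
\frac{5/8-1/4}{\sin^2\theta_1}=\frac8{13}<\cos\frac{360}7.
\]
Hence there are at most six such points. By \eqref{pos}, adding $y$ to $Y$ increases $F$ by at least $30-6\cdot4.4>0$. Only finitely many points can be added in this way. For both assertions we may therefore assume that every point of $\mathbb S^2$ has distance less than $\theta_1$ from $Y$.

\smallskip
\textbf{Step 2: triangulation.} The origin is now interior to $\operatorname{conv}Y$. Triangulate the facets of this polytope by diagonals and project them radially. With $n=\#Y$, this divides $\mathbb S^2$ into $2n-4$ triangles. Their open circumscribed caps contain no point of $Y$, so their circumradii are less than $\theta_1$.

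Every pair $y,y'\in Y$ at distance at most $\theta_4$ is an edge of the triangulation. Indeed, the linear function $w\mapsto w\cdot(y+y')$ takes the value $1+y\cdot y'\ge4/3$ at $y$ and $y'$, and is at most $5/4$ at the other points of $Y$. So $[y,y']$ is an edge of $\operatorname{conv}Y$.

Each edge belongs to two triangles, and $\psi$ vanishes on the pairs that are not edges. Summing \eqref{area} therefore gives
\[
720\ge30(2n-4)+2\sum_{\{y,y'\}\subset Y}\psi(\angle(y,y'))=2F(Y)-120.
\]

\smallskip
\textbf{Step 3: equality.} We have $F(Y_*)=420$, since $2\psi(\theta_2)+\psi(\theta_4)=0$. Conversely, if $F(Y)=420$, every triangle has sides $\theta_2,\theta_2,\theta_4$, and hence angles $60,60,90$. Joining the triangles in pairs along their long sides gives an edge-to-edge tiling by congruent rhombi with angles $90,120,90,120$.

The only nonnegative integer solutions of $90i+120j=360$ are $(4,0)$ and $(0,3)$, so all angles at a given vertex are equal. Adjacent rhombi are thus mirror images in their common side, and one rhombus determines the whole tiling. The same holds for $Y_*$, so the two tilings are congruent.
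\end{proof}

\begin{lemma}[One particle]\label{lem:site}
Let $y_1,\dots,y_n\in\R^3$ be $1$-separated, with $|y_i|\in[1,\lambda_0]$. Let $H$ be a set of pairs $\{i,j\}$ that contains all pairs with $|y_i-y_j|<\lambda_0$ and none with $|y_i-y_j|>\lambda_0$. Then
\[
30n+\sum_{\{i,j\}\in H}\psi(\angle(y_i,y_j))\le420.
\]
In case of equality, $\{0,y_1,\dots,y_n\}=QS$ for some $Q\in O(3)$, and $H$ consists of the $36$ outer bonds.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:euc}(i), Proposition \ref{prop:code} applies to the set $Y$ of directions of the $y_i$. Pairs outside $H$ subtend at least $60$. By \eqref{pos}, the left side is at most $F(Y)\le420$.

Suppose that equality holds, so that $Y=QY_*$. The pairs at angle $\theta_2<60$ belong to $H$. So do those at angle $\theta_4$, because $\psi(\theta_4)>0$. By Lemma \ref{lem:euc}(i), no other pair belongs to $H$, and the eight points in the short directions have norm $1$. A point of norm $r$ in a long direction satisfies $1+r^2-2r/\sqrt3\ge1$, which forces $r=\lambda_0$.
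\end{proof}

\subsection{Summation over the particles}
\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\deg x$ be the number of bonds at $x$. Let $\tau(x)$ be the sum of $\psi$ over the angles at $x$ of all bonded triangles containing $x$. Lemmas \ref{lem:site} and \ref{lem:euc}(ii) give
\[
30\deg x+\tau(x)\le420,\qquad\sum_x\tau(x)\ge0.
\]
In the periodic case the sum runs over one period. The mean degree is therefore at most $14$, which proves both bounds.

If the mean degree of a periodic set is $14$, then equality holds in Lemma \ref{lem:site} at every point. Thus $X\cap\overline B(x,\lambda_0)=x+Q_xS$ for every $x\in X$. Two bonded points $x,y$ belong to a set of four pairwise bonded points. This set is an affine basis of both $x+Q_x\Lambda$ and $y+Q_y\Lambda$, so these two copies of $\Lambda$ coincide. By induction along bonds, $X$ contains a whole congruent copy of $\Lambda$. It contains nothing else, since the covering radius of $\Lambda$ is less than $1$. The converse is clear.
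\end{proof}

\section{Wider wells and proof of Theorem \ref{thm2}}\label{sec:wide}

\subsection{Combinatorial setup}
From now on $0\le\ep\le1/100$. An \emph{$\ep$-configuration} is a finite set $X\subset\R^3$ with mutual distances at least $1-\ep$. Its \emph{bonds} are the pairs at distance at most $\lambda_0+\ep$. We write $\Nb(x)=X\cap\overline B(x,\lambda_0+\ep)$ and $\deg x=\#\Nb(x)-1$. An absolute constant $\delta\in(0,1/100]$ will be fixed in Lemma \ref{lem:rigid}.

\begin{definition}\label{def:frame}
A \emph{frame} at $x\in X$ is a bijection $f:S\to\Nb(x)$ with $f(0)=x$ that maps bonds to bonds and satisfies $\max_s|f(s)-x-Qs|\le\delta$ for some $Q\in O(3)$. We call $x$ the \emph{base point} of $f$. A point is \emph{regular} if it has a frame. The set of the other points is denoted by $\partial X$.
\end{definition}

A frame also maps non-bonds to non-bonds, since non-bonded points of $S$ are at least $\sqrt{8/3}$ apart. The \emph{strain} $u(f)\in\R^{50}$ of a frame has the components
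\begin{equation}\label{strain}
u_{st}(f):=\frac{|f(s)-f(t)|}{|s-t|}-1,\qquad\{s,t\}\text{ a bond of }S.
\end{equation}
Let $m_1,m_2,m_3,m_4$ be the means of these components over the short radial, long radial, short outer and long outer bonds, in this order. Put $\one=(1,\dots,1)\in\R^{50}$.

\subsection{Rigidity of a star}
\begin{lemma}\label{lem:rigid}
If $\delta$ is small enough, the following hold for every frame $f$ at a point $x$, with $u=u(f)$.
\begin{enumerate}
\item[(i)] There is $Q(f)\in O(3)$ with $f(s)=x+Q(f)(s+v_s(u))$ for all $s\in S$. Here the $v_s$ are fixed smooth functions near $0\in\R^{50}$, with $v_0=0$ and $v_s(t\one)=ts$ for small $t\in\R$.
\item[(ii)] $m_4=m_1+O(|u|^2)$ and $m_3=\frac13m_1+\frac23m_2+O(|u|^2)$.
\item[(iii)] $|u|\le C\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a cell $\{0,t_1,t_2,t_3\}$. Let $Q(f)$ carry the Gram--Schmidt basis of $(t_i)$ to that of $(f(t_i)-x)$. The vectors $Q(f)^{-1}(f(t_i)-x)$ are then smooth functions of the six edge lengths.

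The cells containing $0$ are connected through common faces. Each further point is thus determined by its distances from three earlier points, up to reflection in their plane. The cells are nondegenerate, so for small $\delta$ the side of the plane is prescribed and the dependence on the lengths is smooth. For the strain $t\one$, this construction returns $(1+t)S$.

(ii) By (i), $|v_s|\le C|u|$ and
\[
u_{st}=\frac{(s-t)\cdot(v_s-v_t)}{|s-t|^2}+O(|u|^2).
\]
The four means of the linear terms are $G$-invariant linear forms in $v$. To compute them we may replace $v$ by its $G$-average. The stabilizer of $s\ne0$ fixes only the line $\R s$, so the averaged field equals $as$ on short vectors and $bs$ on long vectors, for some $a,b\in\R$.

If $s$ is short, $t$ is long and they are bonded, then $s\cdot t=2/3$ and $(s-t)\cdot(as-bt)=(a+2b)/3$. The four linear means are therefore $a$, $b$, $(a+2b)/3$ and $a$.

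(iii) By (ii),
\[
(m_1+\ep)+(m_3+\ep)+\tfrac23(\ep-m_2)+\tfrac43(\ep-m_4)=4\ep+O(|u|^2).
\]
We have $u_{st}+\ep\ge0$ on short bonds and $\ep-u_{st}\ge0$ on long bonds. The left side is a combination of these $50$ nonnegative numbers with fixed positive coefficients. Hence $|u|\le C\ep+C|u|^2$. Since $|u|\le C\delta$, the last term can be absorbed when $\delta$ is small.
\end{proof}

We now fix $\delta$. We also fix $L\ge1$ such that, for every frame, $|v_s(u)|\le L\ep$ and each bond length differs from its value in $S$ by at most $L\ep$. In particular, regular points have $(\ep,L)$-bcc neighbourhoods. From now on we assume $L\ep\le1/100$.

\subsection{The cost of irregular points}
\begin{proposition}\label{prop:gap}
There are $\ep_0,c_0>0$ such that every $\ep$-configuration with $\ep\le\ep_0$ satisfies
\[
\sum_{x\in X}(14-\deg x)\ge c_0\,\#\partial X.
\]
\end{proposition}

\begin{proof}
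To each bonded triangle we associate a \emph{rounded} triangle. If it has a regular vertex, replace each side length by the nearer of $1$ and $\lambda_0$. This gives the sides of the corresponding triangle of $S$. Otherwise replace each side length by the nearest number in $[1,\lambda_0]$. In both cases the lengths change by at most $L\ep$.

Define $\tau(x)$ as before, using the angles of the rounded triangles, and put
\[
\sigma(x):=420-30\deg x-\tau(x).
\]
Lemma \ref{lem:euc}(ii) gives $\sum_x\tau(x)\ge0$, so $30\sum_x(14-\deg x)\ge\sum_x\sigma(x)$. At a regular point, $\deg x=14$ and $\tau(x)=24\psi(\theta_2)+12\psi(\theta_4)=0$, so $\sigma(x)=0$. It remains to bound $\sigma$ below on $\partial X$ by a positive constant, for small $\ep$.

If no such bound holds, there are $\ep_k\to0$ and irregular points $x_k$ of $\ep_k$-configurations with $\sigma(x_k)<1/k$. Translate $x_k$ to $0$. The degrees are bounded. Along a subsequence, the number $n$ of neighbours and the set $H$ of bonds among them are constant, and the neighbours converge to points $y_1,\dots,y_n$.

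These points and $H$ satisfy the hypotheses of Lemma \ref{lem:site}. The rounded angles converge to the angles of the limit, and $\psi$ is continuous on $[\theta_1,\theta_4]$. Hence equality holds in that lemma. Its equality case shows that $x_k$ has a frame for large $k$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:iso}
Every $\ep$-configuration satisfies $\#\partial X\ge c(\#X)^{2/3}$.
\end{lemma}

\begin{proof}
We use the isoperimetric argument familiar from contact numbers \cite{Be}. Let $\Omega$ be the union of the open balls of radius $0.9$ about the points of $X$. Its volume is at least $c\,\#X$.

Let $f$ be a frame at $x$, with $Q$ as in Definition \ref{def:frame}, and let $|w-x|=0.9$. There is $s\in\Lambda$ with $|w-x-Qs|<0.65$. Then $|s|<1.55$, so $s\in S$ and $|w-f(s)|<0.66$. Hence $w\in\Omega$.

Thus $\partial\Omega$ is covered by the spheres about the points of $\partial X$, and its area is at most $4\pi\,\#\partial X$. The isoperimetric inequality concludes the proof.
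\end{proof}

\subsection{Crystallization for the square well}
\begin{proof}[Proof of Theorem \ref{thm2}]
A set $X$ of $N$ points with finite energy is an $\ep$-configuration. By Proposition \ref{prop:gap},
\begin{equation}\label{swlow}
\E[V_\lambda](X)=-\frac12\sum_x\deg x\ge-7N+\frac{c_0}2\#\partial X.
\end{equation}
Lemma \ref{lem:iso} now gives the lower bound.

Let $X_N$ consist of $N$ points of $\Lambda$ nearest to the origin. For each $z\in\Lambda\setminus\{0\}$, at most $C|z|N^{2/3}$ points $x\in X_N$ have $x+z\notin X_N$. Therefore
\begin{equation}\label{upper}
\E[V](X_N)\le N\eb[V]+CN^{2/3}\sum_{z\in\Lambda\setminus\{0\}}|z|\,|V(|z|)|
\end{equation}
whenever the series converges. For $V=V_\lambda$ this is the upper bound. Comparing it with \eqref{swlow} shows that a minimizer has $\#\partial X\le CN^{2/3}$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\lambda<\lambda_0$, and apply Proposition \ref{prop:gap} with $\ep=0$ to a $1$-separated set. Each regular point has six bonds of length exactly $\lambda_0$, which do not contribute to $\E[V_\lambda]$. Hence
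\[
\E[V_\lambda](X)\ge-7N+\tfrac{c_0}2\#\partial X+3(N-\#\partial X)\ge-(7-c)N.
\]
The ground-state energy per particle therefore jumps at $\lambda_0$.
\end{remark}

\section{Potentials of infinite range and proof of Theorem \ref{thm3}}\label{sec:long}

Throughout this section $p>6$, $\eta\le1$, and $V$ satisfies (A)--(D).

\subsection{Minimum distance}
The following argument is that of \cite[Lemma 2.2]{T}.

\begin{lemma}\label{lem:sep}
Let $K$ be large enough in terms of $p$. If no subset of a finite set $X$ has lower energy than $X$, then $X$ is an $\ep$-configuration.
\end{lemma}

\begin{proof}
Let $M$ be the largest number of points of $X$ in an open ball of diameter $1-\ep$, and let $I$ be such a set of $M$ points. A unit cube contains at most $CM$ points of $X$, and $V(r)\ge-C(1+r)^{-p}$. The energy of $X$ is finite, being at most that of the empty set. Thus
\[
0\ge\E[V](X)-\E[V](X\setminus I)\ge\tfrac12KM(M-1)-CM^2.
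\]
For $K>4C$ this excludes $M\ge2$.
\end{proof}

\subsection{Charts}
Let $X$ be a nonempty $\ep$-configuration. Then $\partial X\ne\emptyset$ by Lemma \ref{lem:iso}.

Distinct distances in $S$ differ by more than $4\delta$. Consider a map into $S$, defined on a subset of $S$ that contains a cell through $0$. If the map fixes $0$ and changes distances by at most $4\delta$, then it is isometric. It therefore extends to a unique orthogonal map. This map takes a cell to a cell, hence a basis of $\Lambda$ to a basis, and so belongs to $G$.

This observation has two consequences. First, the frames at a regular point are exactly the $48$ maps $f\circ g$, $g\in G$, where $f$ is any one of them. Second, let $f$ be a frame, let $s\in S$, and suppose that $f(s)$ has a frame $f'$. Apply the observation to $t\mapsto(f')^{-1}(f(s+t))$ on $S\cap(S-s)$. We obtain a unique frame $T_sf$ at $f(s)$ such that
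\begin{equation}\label{move}
(T_sf)(t)=f(s+t)\qquad\text{for }t\in S\cap(S-s).
\end{equation}
Whenever the base points involved are regular,
\begin{equation}\label{rel}
T_0=\mathrm{id},\qquad T_tT_s=T_{s+t}\quad\text{if }s,t,s+t\in S.
\end{equation}
To see this, take a cell $\Delta$ containing $0,s,s+t$. By \eqref{move}, the frames $T_tT_sf$ and $T_{s+t}f$ agree on the cell $\Delta-s-t$, so they are equal. In particular, $T_s$ is injective, with inverse $T_{-s}$.

The vectors
\[
b_1=\tfrac1{\sqrt3}(1,-1,-1),\qquad b_2=\tfrac1{\sqrt3}(-1,1,-1),\qquad b_3=\tfrac1{\sqrt3}(-1,-1,1)
\]
form a basis of $\Lambda$. Their seven nonempty subset sums, together with the negatives of these sums, make up $S\setminus\{0\}$. By \eqref{rel}, the $T_{b_i}$ commute and generate all the $T_s$.

A word of length $n$ in the $T_s$ can thus be reduced to the form $T_{b_1}^{n_1}T_{b_2}^{n_2}T_{b_3}^{n_3}$ through words of length at most $Cn$. Each letter moves the base point by less than $2$. So if $\operatorname{dist}(x,\partial X)\ge Cn$, with $C$ large, the word is defined on every frame at $x$, and its value depends only on the sum of its letters.

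Fix a sufficiently large absolute constant $A$ and put
\begin{equation}\label{rho}
\rho(x):=\operatorname{dist}(x,\partial X)/A.
\end{equation}
If $\rho(x)\ge1$ and $f$ is a frame at $x$, we obtain frames $T_zf$ for $z\in\Lambda$, $|z|\le10\rho(x)$. They satisfy $T_sT_zf=T_{z+s}f$ within this range. Let $\varphi_f(z)$ be the base point of $T_zf$, so that $\varphi_f(z+s)=(T_zf)(s)$.

\begin{lemma}\label{lem:chart}
Let $\ep$ be small enough, and let $f$ be a frame at $x$ with $\rho=\rho(x)\ge1$. On $\Lambda\cap\overline B(0,\rho)$, the map $\varphi_f$ is injective and satisfies
\[
|z|/1.1\le|\varphi_f(z)-x|\le1.1|z|.
\]
The image of this set contains $X\cap B(x,\rho/2)$.
\end{lemma}

\begin{proof}
Interpolate $\varphi_f$ affinely on the Delaunay tetrahedra to obtain $\Phi:B(0,4\rho)\to\R^3$. On each convex set $z+\operatorname{conv}S$, Lemma \ref{lem:rigid} gives $|D\Phi-Q(T_zf)|\le C\ep$. The interiors of these sets cover the ball. For small $\ep$, the map $\Phi$ is therefore $1.1$-Lipschitz and locally $1.1$-bi-Lipschitz, and in particular a local homeomorphism.

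As in \cite{J}, we lift the segments issuing from $x$. A segment of length at most $3\rho$ lifts to a path from $0$ of length at most $3.3\rho$. This defines a continuous inverse branch $\Psi:B(x,3\rho)\to B(0,4\rho)$ with $\Psi(x)=0$, and $\Psi$ is $1.1$-Lipschitz. By connectedness, $\Psi\circ\Phi=\mathrm{id}$ on $B(0,2\rho)$. This gives injectivity and the two inequalities on $\Lambda\cap B(0,2\rho)$.

Given $y\in X\cap B(x,\rho/2)$, choose $z\in\Lambda$ with $|z-\Psi(y)|<0.65$. Then $|z|<2\rho$ and $|\varphi_f(z)-y|<0.72<1-\ep$. Hence $y=\varphi_f(z)$, and $|z|\le1.1|y-x|<\rho$.
\end{proof}

\subsection{Distortion at large distances}
For each $z\in\Lambda\setminus\{0\}$ fix a path $0=z_0,z_1,\dots,z_n=z$ with steps $s_k=z_{k+1}-z_k\in S$. We require that $n\le C|z|$ and that the path stays within distance $2$ of the segment $[0,z]$. Such a path can be formed from vertices of the tetrahedra that the segment meets.

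\begin{lemma}\label{lem:lin}
There are linear forms $\ell_{z,0},\dots,\ell_{z,n}$ on $\R^{50}$, independent of $X$, with
\[
|\ell_{z,k}|\le C,\qquad\sum_k\ell_{z,k}(\one)=|z|,
\]
and with the following property. Let $f$ be a frame at $x$ with $\rho(x)\ge|z|$. Put $u_k=u(T_{z_k}f)$ and $d=|\varphi_f(z)-x|-|z|$. Then
\begin{equation}\label{lin}
\Big|d-\sum_k\ell_{z,k}(u_k)\Big|\le C|z|^2\sum_k|u_k|^2,\qquad d^2\le C|z|^3\sum_k|u_k|^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $Q_k=Q(T_{z_k}f)$ and $R_k=Q_{k-1}^{-1}Q_k$. Let $s=s_{k-1}$ and fix a basis of $\R^3$ in $S\cap(S-s)$. For $t$ in this basis, \eqref{move} and Lemma \ref{lem:rigid}(i) give
\[
R_k\big(t+v_t(u_k)\big)=t+v_{s+t}(u_{k-1})-v_s(u_{k-1}).
\]
Thus $R_k$ is a smooth function of $(u_{k-1},u_k)$, and this function equals $I$ when both arguments are the same multiple of $\one$. Let $A_k$ be the skew-symmetric part of its linear term. As a linear function of $(u_{k-1},u_k)$, it vanishes at $(\one,\one)$. Since $R_k$ is orthogonal,
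\[
R_k=I+A_k+O(|u_{k-1}|^2+|u_k|^2).
\]

Put $\mu=\sum_k|u_k|$. Orthogonality and the identity
\[
R_1\cdots R_k-I=\sum_{j\le k}R_1\cdots R_{j-1}(R_j-I)
\]
give first $R_1\cdots R_k=I+O(\mu)$, and then $R_1\cdots R_k=I+\sum_{j\le k}A_j+O(\mu^2)$. No smallness of $\mu$ is needed here. Now
\[
Q_0^{-1}(\varphi_f(z)-x)=\sum_{k<n}R_1\cdots R_k\big(s_k+v_{s_k}(u_k)\big)=:z+w.
\]
It follows that $|w|\le C|z|\mu$ and
\[
w=\sum_{k<n}Dv_{s_k}(0)u_k+\sum_{j=1}^{n-1}A_j(z-z_j)+O(|z|\mu^2).
\]

Define $\sum_k\ell_{z,k}(u_k)$ to be the scalar product of the two sums on the right with $z/|z|$. Since $A_j$ is skew-symmetric and $z-z_j$ lies within distance $2$ of $\R z$, we have $|z\cdot A_j(z-z_j)|\le2|z||A_j|$. Hence $|\ell_{z,k}|\le C$. Substituting $\one$ for every $u_k$ gives $\sum_ks_k\cdot z/|z|=|z|$.

Finally, for every $w\in\R^3$,
\[
0\le|z+w|-|z|-\frac{z\cdot w}{|z|}\le\frac{|w|^2}{2|z|}.
\]
The two quantities in \eqref{lin} are therefore at most $C|z|\mu^2$ and $C|z|^2\mu^2$. By the Cauchy--Schwarz inequality, $\mu^2\le C|z|\sum_k|u_k|^2$.
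\end{proof}

\subsection{The mean strain and boundary errors}
Let $\F$ be the set of all frames of $X$, and put
\begin{equation}\label{BDU}
B:=\#\partial X,\qquad D:=\frac1{48}\sum_{f\in\F}|u(f)|^2,\qquad U:=\frac1{48}\sum_{f\in\F}u(f).
\end{equation}
To first order, the total strain $U$ is a dilation.

\begin{lemma}\label{lem:mean}
There is $t\in\R$ such that $U=t\one+O(B+D)$.
\end{lemma}

\begin{proof}
Averaging over the frames at $x$ replaces each component of $u(f)$ by the mean $m_i(x)$ of its class. The components of $U$ are thus the four numbers $M_i=\sum_{x\text{ regular}}m_i(x)$.

A long bond at distance more than $3$ from $\partial X$ is radial for its two endpoints and outer for their four common neighbours. Its strain enters $M_2$ with weight $2/6$ and $M_4$ with the equal weight $4/12$. There are $O(B)$ other long bonds, so $M_2=M_4+O(B)$.

Lemma \ref{lem:rigid}(ii) gives $M_1=M_4+O(D)$ and $M_3=\frac13M_1+\frac23M_2+O(D)$. We may therefore take $t=M_4$.
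\end{proof}

Let $\F_z$ be the set of frames whose base point satisfies $\rho(x)\ge|z|$. By separation, at most $C|z|^3B$ points have $\rho(x)<|z|$. The map $T_{z_k}:\F_z\to\F$ is injective, so it misses at most $C|z|^3B$ frames. Consequently,
\begin{equation}\label{count}
\begin{gathered}
\frac{\#\F_z}{48}=\#X+O(|z|^3B),\qquad\frac1{48}\sum_{f\in\F_z}|u(T_{z_k}f)|^2\le D,\\
\frac1{48}\sum_{f\in\F_z}u(T_{z_k}f)=t\one+O(|z|^3B+D).
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm3}}
Fix $K$ as in Lemma \ref{lem:sep}. Fix $\ep_1\le\ep_0$ so that Lemma \ref{lem:chart} applies for $\ep\le\ep_1$. We first prove that, for small $\eta$, every $\ep$-configuration $X$ with $N$ points satisfies
\begin{equation}\label{goal}
\E[V](X)\ge N\eb[V]+c(B+D).
\end{equation}
Write $2\E[V](X)=\Sigma_1+\Sigma_2$, where $\Sigma_1$ is the sum over ordered bonded pairs and $\Sigma_2$ is the sum over the other ordered pairs.

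\smallskip
\textbf{Step 1: the bonds.} Put $e_0=\sum_{s\in S\setminus\{0\}}V(|s|)\le-14+14\eta$. By (A), a point $x\in\partial X$ contributes to $\Sigma_1$ at least
\[
-\deg x\ge e_0+(14-\deg x)-14\eta.
\]
By (B) and the choice of $L$, a point with a frame $f$ contributes at least
\[
e_0+\sum_{s\in S\setminus\{0\}}\Big(|s|V'(|s|)\,u_{0s}(f)+u_{0s}(f)^2\Big).
\]
Let $D_0=\frac1{48}\sum_{f\in\F}\sum_{s\ne0}u_{0s}(f)^2$. Each bond lies in boundedly many sets $\Nb(x)$, and only $O(B)$ bonds have no regular endpoint. Hence $D\le C(D_0+B)$, and so $c_0B+D_0\ge c_1(B+D)$ for an absolute $c_1>0$.

Now average over frames and sum over points. Proposition \ref{prop:gap} and Lemma \ref{lem:mean} give
\begin{equation}\label{S1}
\Sigma_1\ge\sum_{s\in S\setminus\{0\}}\Big(NV(|s|)+t|s|V'(|s|)\Big)+(c_1-C\eta)(B+D).
\end{equation}

\smallskip
\textbf{Step 2: pairs outside the charts.} Let $f$ be a frame at $x$. By Lemma \ref{lem:chart}, the points $\varphi_f(z)$ with $z\in\Lambda\setminus S$ and $|z|\le\rho(x)$ are distinct. They are not bonded to $x$, because $\sqrt{8/3}/1.1>\lambda_0+\ep$.

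All other points not bonded to $x$ are at distance at least $\rho(x)/2$ from $x$. By (C), their total contribution is at least $-C\eta(1+\rho(x))^{3-p}$. If $\rho(x)<1$, and in particular if $x\in\partial X$, this bound holds for the contribution of all points not bonded to $x$. Since $p>6$,
\[
\sum_{x\in X}(1+\rho(x))^{3-p}\le\sum_{y\in\partial X}\sum_{x\in X}\big(1+|x-y|/A\big)^{3-p}\le CB.
\]
Therefore
\begin{equation}\label{S2a}
\Sigma_2\ge\sum_{z\in\Lambda\setminus S}\frac1{48}\sum_{f\in\F_z}V(|\varphi_f(z)-f(0)|)-C\eta B.
\end{equation}

\smallskip
\textbf{Step 3: resummation.} Let $z\in\Lambda\setminus S$ and $f\in\F_z$. Taylor's formula on $[|z|/1.1,1.1|z|]$, together with (C) and \eqref{lin}, gives
\[
V(|\varphi_f(z)-f(0)|)\ge V(|z|)+V'(|z|)\sum_k\ell_{z,k}(u_k)-C\eta|z|^{1-p}\sum_k|u_k|^2.
\]
We sum over $f$, using \eqref{count}, the bound $n\le C|z|$ and the properties of the $\ell_{z,k}$. The term of index $z$ in \eqref{S2a} is then at least
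\[
NV(|z|)+t|z|V'(|z|)-C\eta\big(|z|^{3-p}B+|z|^{2-p}D\big).
\]
The errors are summable over $\Lambda$, again because $p>6$. Adding \eqref{S1}, we obtain
\[
2\E[V](X)\ge2N\eb[V]+t\sum_{z\in\Lambda\setminus\{0\}}|z|V'(|z|)+(c_1-C\eta)(B+D).
\]
The middle term vanishes by (D). This proves \eqref{goal} once $\eta$ is small in terms of $p$. We also take $\eta$ so small that $\eb[V]\le-6$.

\smallskip
\textbf{Step 4: conclusion.} Let $X$ be any set of $N$ points. Choose a subset $X'$ of least energy and put $N'=\#X'$. By Lemma \ref{lem:sep}, inequality \eqref{goal} and Lemma \ref{lem:iso},
\[
\E[V](X)\ge\E[V](X')\ge N\eb[V]+6(N-N')+c(N')^{2/3}\ge N\eb[V]+c'N^{2/3}.
\]
The upper bound follows from \eqref{upper}.

Finally, let $X$ be a minimizer. No subset of $X$ has lower energy: otherwise we could lower $\E[V](X)$ by moving the remaining points far from that subset and from one another. So $X$ is an $\ep$-configuration, and \eqref{goal} and \eqref{upper} give $\#\partial X\le CN^{2/3}$. \qed

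\appendix

\section{Proof of Lemma \ref{lem:sph}}\label{app}

Put $x=\cos a$, $y=\cos b$ and $z=\cos c$, and let $\gamma$ be the angle opposite $c$. We use three classical formulas for the spherical excess:
\begin{gather}
\cos\frac E2=\frac{1+x+y+z}{4\cos\frac a2\cos\frac b2\cos\frac c2},\qquad
\tan\frac E2=\frac{\sqrt{1-x^2-y^2-z^2+2xyz}}{1+x+y+z},\label{ex1}\\
\cot\frac E2=\frac{\cot\frac a2\cot\frac b2+\cos\gamma}{\sin\gamma}.\label{ex2}
\end{gather}
Every triple in $[\theta_1,\theta_4]^3$ gives the sides of a nondegenerate spherical triangle.

\medskip
\emph{Claim 1: on $[\theta_1,\theta_4]^3$, the area is strictly concave in each side separately.}

In this computation we use radians. Fix $a$ and $b$, and put $h=c/2$, $e=E/2$ and $\kappa=(x+y)/2$. By \eqref{ex1}, $\cos e$ is a positive constant times $\kappa\sec h+\cos h$. Set
\[
t=\tan h,\qquad q=\frac{\cos^2h-\kappa}{\cos^2h+\kappa}=\frac{1+z-x-y}{1+x+y+z}.
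\]
Then $q>0$, because $x,y,z\in[1/3,5/8]$. Differentiating with respect to $h$ gives
\[
(\cos e)'=-tq\cos e,\qquad(\cos e)''=\big(t^2-(1+t^2)q\big)\cos e.
\]
Hence $e'=tq\cot e$, and
\begin{align*}
-e''\tan e&=t^2(1+q^2\cot^2e)-(1+t^2)q\\
&\ge2t^2q\cot e-(1+t^2)q=(1+t^2)\,q\,\big((1-z)\cot e-1\big).
\end{align*}
The radicand in \eqref{ex1} equals $(1-x^2)(1-z^2)-(y-xz)^2$, which is at most $\frac89(1-z^2)$. Also $1+x+y+z\ge\frac53+z$. Therefore
\[
(1-z)^2\cot^2e\ge\frac{(1-z)(5+3z)^2}{8(1+z)}\ge\frac{\frac38\cdot36}{13}>1,
\]
and $e''<0$.

\medskip
\emph{Claim 2: the lemma holds if $a,b,c\le\theta_4$.}

The nodes $\theta_i$ divide $[\theta_1,\theta_4]^3$ into $27$ boxes. On each box the right side of \eqref{area} is affine. By Claim 1, the difference of the two sides attains its minimum over a box only at vertices.

Up to permutation there are $20$ vertices $(\theta_i,\theta_j,\theta_k)$. The table lists the area $E$, computed from \eqref{ex1} and rounded down, and the exact value $R$ of the right side of \eqref{area}.
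\[
\begin{array}{c|cc||c|cc||c|cc||c|cc}
ijk&E&R&ijk&E&R&ijk&E&R&ijk&E&R\\ \hline
111&22.1&16.8&123&27.0&25.6&222&25.5&23.4&244&37.2&36.6\\
112&23.1&19.0&124&28.1&27.8&223&28.5&27.8&333&37.2&36.6\\
113&25.5&23.4&133&30.7&30.0&224&30&30&334&39.9&38.8\\
114&26.4&25.6&134&32.6&32.2&233&32.5&32.2&344&43.0&41.0\\
122&24.3&21.2&144&35.1&34.4&234&34.6&34.4&444&46.5&43.2
\end{array}
\]
The entry $224$ is exact, since this triangle has angles $60,60,90$. In every other entry $E>R$.

\medskip
\emph{Claim 3: if $a\le b\le c$ and $c>\theta_4$, then $-\frac{119}{169}\le\cos\gamma\le\frac14$.}

Let $r<\theta_1$ be the circumradius. At the vertex of $\gamma$, the arc to the circumcentre makes with the side $a$ an angle whose cosine is
\[
\frac{\tan(a/2)}{\tan r}\ge\frac{\tan(\theta_1/2)}{\tan\theta_1}=\frac5{13}.
\]
The same holds for the side $b$. So $\gamma\le2\arccos\frac5{13}$, which is the lower bound.

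For the upper bound, suppose that $\cos\gamma>0$. Then $0<z-xy\le y(1-x)$. This gives $x\ge y>0$, and then $z>0$. Consequently,
\[
\cos\gamma=\frac{z-xy}{\sin a\sin b}\le\frac{z(1-x)}{\sin a\sin b}=\frac{z\tan(a/2)}{\sin b}\le\frac z{1+y}\le\frac z{1+z}\le\frac14.
\]

\medskip
\emph{Claim 4: if $a\le b\le c$ and $c>\theta_4$, then \eqref{area} holds strictly.}

For $\theta\in[\theta_1,\theta_4]$ we have
\begin{equation}\label{chord}
\psi(\theta)\le2.2\Big(2-\tfrac{12}7\big(\cot^2\tfrac\theta2-2\big)\Big).
\end{equation}
Indeed, $\theta=2\arccot\sqrt w$ is a convex function of $w=\cot^2(\theta/2)$. So $\psi$ is convex in $w$ between consecutive nodes, and it suffices to check the nodes. There $w$ takes the values
\[
\tfrac{13}3,\qquad2+\sqrt3,\qquad\tfrac{4+\sqrt3}{4-\sqrt3},\qquad2.
\]
The bracket in \eqref{chord} then equals $-2$, $-0.96\ldots$, $1.09\ldots$ and $2$, whereas $\psi/2.2$ equals $-2$, $-1$, $1$ and $2$.

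Put $a'=\min(a,\theta_4)$, $b'=\min(b,\theta_4)$ and $P=\cot\frac{a'}2\cot\frac{b'}2\in[2,\frac{13}3]$. We have $\psi(a)\le\psi(a')$, $\psi(b)\le\psi(b')$ and $\psi(c)=0$. By \eqref{chord} and the arithmetic-geometric mean inequality,
\begin{equation}\label{target}
30+\psi(a)+\psi(b)+\psi(c)\le38.8-\tfrac{52.8}7(P-2)\le53.9-7.54P.
\end{equation}

On the other hand, \eqref{ex2} gives
\[
\cot\frac E2\le\frac{P+\cos\gamma}{\sin\gamma}=\frac{P+1}2\cot\frac\gamma2+\frac{P-1}2\tan\frac\gamma2.
\]
The right side is convex in $\gamma$. Evaluating it at the two endpoints from Claim 3, we find
\[
E\ge\min\Big\{2\arccot\frac{169P-119}{120},\ 2\arccot\frac{4P+1}{\sqrt{15}}\Big\}.
\]
The function $2\arccot M$ is convex for $M>0$. Its tangents at $M=4.5$ and $M=4$ give, in degrees,
\[
2\arccot M\ge49.3-5.4M,\qquad2\arccot M\ge55-6.75M.
\]
Applying the first bound to the first term and the second bound to the second term yields
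\[
E\ge\min\{54.6-7.61P,\ 53.2-6.98P\}.
\]
These two quantities exceed the right side of \eqref{target} by $0.7-0.07P$ and $0.56P-0.7$. Both differences are positive on $[2,\frac{13}3]$.

\medskip
Claims 2 and 4 prove the lemma. \qed

\section{Notation}
\begin{center}
\begin{tabular}{ll}
$\Lambda,\ \lambda_0,\ S$&the bcc lattice, its second distance and its star, Section 1.1\\
$\eb[V]$&energy per particle of $\Lambda$, Section 1.1\\
$G,\ Y_*$&symmetry group and directions of $S$, Section \ref{sec:sharp}\\
$\theta_i,\ \psi$&the nodes and the angular weight, \eqref{psi}\\
$\Nb(x),\ \partial X$&neighbourhood of $x$ and set of irregular points, Section \ref{sec:wide}\\
$u(f),\ m_i$&strain of a frame and its four means, \eqref{strain}\\
$T_z,\ \varphi_f,\ \rho$&transport of frames, charts and their radius, \eqref{move}--\eqref{rho}\\
$B,\ D,\ U$&number of irregular points, squared strain and total strain, \eqref{BDU}
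\end{tabular}
\end{center}

\begin{thebibliography}{99}
\bibitem{BDP} L. B\'etermin, L. De Luca and M. Petrache, \emph{Crystallization to the square lattice for a two-body potential}, Arch. Ration. Mech. Anal. 240 (2021), 987--1053.
\bibitem{Be} K. Bezdek, \emph{Contact numbers for congruent sphere packings in Euclidean 3-space}, Discrete Comput. Geom. 48 (2012), 298--309.
\bibitem{BL} X. Blanc and M. Lewin, \emph{The crystallization conjecture: a review}, EMS Surv. Math. Sci. 2 (2015), 255--306.
\bibitem{BCS} A. Burrows, S. Cooper and P. Schwerdtfeger, \emph{Instability of the body-centered cubic lattice within the sticky hard sphere and Lennard-Jones model obtained from exact lattice summations}, Phys. Rev. E 104 (2021), 035306.
\bibitem{FTo} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.
\bibitem{FT} L. Flatley and F. Theil, \emph{Face-centered cubic crystallization of atomistic configurations}, Arch. Ration. Mech. Anal. 218 (2015), 363--416.
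\bibitem{H} T. C. Hales, \emph{A proof of the Kepler conjecture}, Ann. of Math. 162 (2005), 1065--1185.
\bibitem{HR} R. C. Heitmann and C. Radin, \emph{The ground state for sticky disks}, J. Stat. Phys. 22 (1980), 281--287.
\bibitem{J} F. John, \emph{Rotation and strain}, Comm. Pure Appl. Math. 14 (1961), 391--413.
\bibitem{KS} G. Kuperberg and O. Schramm, \emph{Average kissing numbers for non-congruent sphere packings}, Math. Res. Lett. 1 (1994), 339--344.
\bibitem{Le} J. Leech, \emph{The problem of the thirteen spheres}, Math. Gaz. 40 (1956), 22--23.
\bibitem{LW} S. Luo and J. Wei, \emph{On exact solutions to three-dimensional Yukawa lattice model and BCC to FCC phase transitions}, arXiv:2610.31456.
\bibitem{MN} C. B. Muratov and M. Novaga, \emph{BCC optimality for the three-dimensional Coulomb lattice energy}, arXiv:2610.29732.
\bibitem{QCHL} Z. Qiu, X. Cheng, H. Hao and J. Liu, \emph{Body-centred cubic and face-centred cubic lattices as minimizers of the three-dimensional Epstein zeta function}, arXiv:2612.01679.
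\bibitem{SW} K. Sch\"utte and B. L. van der Waerden, \emph{Das Problem der dreizehn Kugeln}, Math. Ann. 125 (1953), 325--334.
\bibitem{SNV} J. Serrano-Ill\'an, G. Navascu\'es and E. Velasco, \emph{Noncompact crystalline solids in the square-well potential}, Phys. Rev. E 73 (2006), 011110.
\bibitem{Su} A. S\"ut\H{o}, \emph{Crystalline ground states for classical particles}, Phys. Rev. Lett. 95 (2005), 265501.
\bibitem{T} F. Theil, \emph{A proof of crystallization in two dimensions}, Comm. Math. Phys. 262 (2006), 209--236.
\bibitem{three} \emph{On BCC crystallization for three-point periodic Coulomb systems}, arXiv:2612.23538.
\end{thebibliography}

\end{document}
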